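# Sampling under a Poincaré Inequality: Near-Linear Query Lower Bounds in the Dimension and the Condition Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Poincaré inequality is a standard assumption in non-log-concave sampling. The known guarantees under it scale with $\kappa\Delta$, where $\kappa$ is the condition number and $\Delta$ is the log-warmness of the initial Gaussian. Without a warm start, $\Delta$ is of order the dimension $d$. We show that no algorithm avoids this product. For $C\log\kappa\le\Delta\le d$, sampling to total variation error $1/2$ requires $\Omega(\kappa\Delta/\log^2(\kappa\Delta))$ queries, even if a global minimizer is given and each query returns all derivatives of the potential. In particular, $\Omega(d/\log d)$ queries are needed at a constant condition number. The bound also holds for restricted Gaussian oracles, for which the proximal sampler attains it up to logarithmic factors. Under a log-Sobolev inequality we obtain the bound $\Omega(\kappa/\log^2\kappa)$. To prove the Poincaré inequality for the hard targets, we localize them, one block of coordinates at a time, to a thin tube on which they are product measures.

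**Keywords:** Poincaré inequality, non-log-concave sampling, query complexity

## 1 Introduction

Many sampling algorithms discretize the Langevin dynamics
$$dX_t=-\nabla V(X_t)\,dt+\sqrt2\,dB_t ,$$
whose equilibrium is the Gibbs measure $\mu\propto e^{-V}$ on $\mathbb R^d$. Rescale space so that $\|\nabla^2V\|\le1$. The cost of sampling then depends on $d$, on the reciprocal $\kappa$ of a convexity or isoperimetric constant, and on the initial divergence $\Delta$. What is known depends on the assumption made on $\mu$.

- (strong log-concavity) Gaussian targets already require $\tilde\Omega(\min\{\sqrt\kappa\log d,\,d\})$ gradient queries (Chewi et al., 2023a). At constant $\kappa$ this is only logarithmic in $d$.
- (log-Sobolev inequality) The dynamics mixes in time $O(\kappa\log\Delta)$, and $\tilde O(\kappa\sqrt d)$ gradient queries suffice (Fan et al., 2023; Altschuler and Chewi, 2024).
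- (Poincaré inequality) The dynamics mixes in time $O(\kappa\Delta)$, and discrete algorithms inherit this factor (Chewi et al., 2022; Chen et al., 2022). The samplers of the previous item use $\tilde O(\kappa\Delta\sqrt d)$ gradient queries.

We ask whether the factor $\kappa\Delta$ belongs to these algorithms or to the problem. One might hope that momentum replaces $\kappa$ by $\sqrt\kappa$, as it does for convex potentials in continuous time (Cao et al., 2023), or that annealing removes $\Delta$. To our knowledge, no lower bound polynomial in $d$ was known at bounded $\kappa$ for general algorithms with exact queries. Appendix A reviews the literature.

**The target class.** Let $\gamma_d$ be the standard Gaussian measure on $\mathbb R^d$.

**Assumption 1.** $V\in C^\infty(\mathbb R^d)$, $\|\nabla^2V\|\le1$, and $V(0)=\min V$.

**Assumption 2.** $\mathrm{Var}_\mu(f)\le\kappa\int|\nabla f|^2d\mu$ for all test functions $f$.

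**Assumption 3.** The densities satisfy $\gamma_d\le e^{\Delta}\mu$.

Assumption 1 hands the algorithm a global minimizer. Under it, Assumption 3 holds with $\Delta=\frac d2\log(e\int|x|^2d\mu/d)$, since Gaussians maximize entropy for a given second moment. Thus $\Delta\approx d$ describes the usual situation in which no warm start is available.

**Our result.** The formal statement is Theorem 3.

**Theorem 1 (informal).** *For $C\log\kappa\le\Delta\le d$, every randomized algorithm that samples all targets satisfying Assumptions 1–3 makes $\tilde\Omega(\kappa\Delta)$ queries. This remains true if a query may return all derivatives of $V$ at a point, or an exact sample from a restricted Gaussian oracle. With the latter oracle, $O(\kappa\Delta)$ queries suffice.*

At constant $\kappa$ and $\Delta=d$, the Poincaré inequality therefore costs $\tilde\Omega(d)$ gradient queries, while the log-Sobolev inequality costs $\tilde O(\sqrt d)$. So the two assumptions are polynomially separated.

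**Our proof strategy.** The starting point is the method of Gong, He and Shen (2025) for low-temperature Gibbs measures. They use a Lyapunov inequality to discard everything outside a thin tube around the optimal set, and compare the measure inside the tube with a product. The resulting Poincaré constant does not record how long the route to the tube is. We make that route as long as Assumption 3 allows.

1. We build a potential with $T$ stages, each hiding a well in one of $K$ places. A stage becomes attractive only when the previous one is in position. A direct use of the Lyapunov function $e^{V/2}$ would have to overcome a Laplacian of order $d$. We instead descend through a nested family of tubes and use only the drift in one normal block at a time. This gives $\kappa=\tilde O(K)$ and $\Delta=\tilde O(T)$.
2. We show that a query tests at most one candidate well of one stage, except with small probability. A counting argument then gives the lower bound $\Omega(KT)$.

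**Summary of contributions.**

- We prove a lower bound $\tilde\Omega(\kappa d)$ for sampling under a Poincaré inequality, including $\Omega(d/\log d)$ at constant $\kappa$.
- We determine the complexity in the restricted Gaussian oracle model up to logarithmic factors: $\tilde\Theta(\kappa\Delta)$ under a Poincaré inequality and $\tilde\Theta(\kappa)$ under a log-Sobolev inequality.

**Relation to the sampling literature.** Our targets are not log-concave, and we claim nothing about the log-concave problem. With gradient queries alone, our lower bound and the upper bound still differ by the cost of sampling one strongly log-concave measure of condition number $3$. That cost is at most $\tilde O(\sqrt d)$, and we do not determine it.

## 2 Preliminaries and Assumptions

The letters $c,C$ denote positive absolute constants that may change between lines. Numbered constants are absolute and fixed. Test functions are $C^1$ and bounded, with bounded gradient.

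### 2.1 Functional Inequalities

**Definition 1.** A probability measure $\mu$ satisfies $\mathrm{PI}(\rho)$ if $\rho\,\mathrm{Var}_\mu(f)\le\int|\nabla f|^2d\mu$ for all test functions. It satisfies $\mathrm{LSI}(\rho)$ if $\rho\,\mathrm{Ent}_\mu(f^2)\le2\int|\nabla f|^2d\mu$.

We use the following classical facts (Bakry et al., 2014).

**Proposition 1.**

1. *If $\nabla^2\Psi\succeq\rho I$ on a convex set, the measure proportional to $e^{-\Psi}$ on that set satisfies $\mathrm{PI}(\rho)$.*
2. *$\mathrm{PI}(\rho)$ and $\mathrm{LSI}(\rho)$ are preserved under products.*
3. *(Euclidean log-Sobolev inequality) If $\int g^2dx=1$, then $\int g^2\log g^2\,dx\le2\int|\nabla g|^2dx$.*
4. *(Rothaus) $\mathrm{Ent}_\mu(f^2)\le\mathrm{Ent}_\mu((f-\mu f)^2)+2\mathrm{Var}_\mu(f)$.*

### 2.2 The Query Model

An algorithm may be randomized and adaptive, and may mix two kinds of queries.

- A *local query* at $\xi$ returns $V(\xi)$ and all derivatives of $V$ at $\xi$.
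- A *restricted Gaussian query* at $\xi$, with step $\eta\in(0,1]$, returns a fresh sample from the density proportional to $\exp(-V(\cdot)-|\cdot-\xi|^2/(2\eta))$ (Lee et al., 2021).

**Definition 2.** $Q_{\rm PI}(d,\kappa,\Delta)$ is the least $N$ such that some algorithm with at most $N$ queries has output law within total variation distance $1/2$ of $\mu$, for every $V$ satisfying Assumptions 1–3. Replacing Assumption 2 by $\mathrm{LSI}(1/\kappa)$ defines $Q_{\rm LSI}(d,\kappa,\Delta)$.

The proximal sampler alternates a Gaussian step of variance $\eta$ with one restricted Gaussian query.

**Proposition 2** (Chen et al., 2022). *Under $\mathrm{PI}(\rho)$, each iteration of the proximal sampler divides the $\chi^2$-divergence to $\mu$ by at least $(1+\rho\eta)^2$. Under $\mathrm{LSI}(\rho)$, the same holds for the KL divergence.*

### 2.3 The Hard Potentials

Fix integers $T,K\ge1$ and set
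$$m=\lceil\log_2(32KT^2)\rceil,\qquad \delta=2^{-m},\qquad r=\sqrt{\Lambda m},\qquad b=104r .$$
Here $\Lambda\ge64$ is an absolute constant, fixed in the proof of Lemma 3. Put $\Gamma=1$ if $K=1$, and $\Gamma=Kr^2$ if $K\ge2$.

**Blocks and secrets.** A point is $x=(y_1,z_1,\dots,y_T,z_T)$, with *key blocks* $y_t\in\mathbb R^m$ and *hole blocks* $z_t\in\mathbb R^3$. Let $R_{\rm key}=13r$. Let $R_{\rm hole}=419K^{1/3}r$ if $K\ge2$, and $R_{\rm hole}=R_{\rm key}$ if $K=1$. Fix two candidate sets:

- $\mathcal P\subset\mathbb R^m$ has $2^m$ points of norm at most $R_{\rm key}-r$, at pairwise distances greater than $6r$;
- $\mathcal Q\subset\mathbb R^3$ has $K$ points of norm at most $R_{\rm hole}-r$, at pairwise distances greater than $2(2b+r)=418r$.

They exist because a maximal $s$-separated subset of a $k$-dimensional ball of radius $R$ has at least $(R/s)^k$ points.

The *secrets* are $p\in\mathcal P^T$ and $q\in\mathcal Q^T$. We also number the blocks consecutively as $u_1,\dots,u_{2T}$, with secrets $(c_1,\dots,c_{2T})=(p_1,q_1,\dots,p_T,q_T)$ and radii $R_j\in\{R_{\rm key},R_{\rm hole}\}$. The gradient in block $j$ is $\nabla_j$.

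**Gates, funnels and walls.** Fix three smooth profiles.

- $\alpha$ is nonincreasing, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$.
- $\varphi$ is nonincreasing, equals $1-s^2/2$ on $[0,1]$, and vanishes on $[2,\infty)$.
- $\omega$ vanishes on $(-\infty,0]$, satisfies $0\le\omega''\le1$, and has $\omega''=1$ on $[1,\infty)$. Hence $s-1\le\omega'(s)\le s$ for $s\ge0$.

Define the gate $a(u)=\alpha(|u|/r)$, the funnel $F(u)=b^2\varphi(|u|/b)$, and the walls $W_j(u)=\omega(|u|-R_j)$. Set
$$\Phi_{2t-1}=a(y_{t-1}-p_{t-1})\,a(z_{t-1}-q_{t-1})\,F(y_t-p_t),\qquad \Phi_{2t}=a(y_t-p_t)\,F(z_t-q_t),$$
where the two gates in $\Phi_1$ are replaced by $1$. Finally, let
$$W=\sum_{j=1}^{2T}W_j(u_j),\qquad \Phi=\sum_{j=1}^{2T}\Phi_j,\qquad U=W-\Phi,\qquad \pi\propto e^{-U},\qquad H=2Tb^2 .$$

The two kinds of block play different roles. A key is almost impossible to guess, but its funnel covers the whole region inside the wall once its gates are open. A hole has a funnel that must be searched for among $K$ places.

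## 3 Step 1: Reduction to a Product Measure on a Tube

We show that the construction yields admissible targets. The proofs are in Appendix B.

### 3.1 Properties of the Hard Potentials

**Lemma 1.** *We have $0\preceq\nabla^2W\preceq I$. There is a constant $C_1$ such that every partial sum $\tilde\Phi$ of the $\Phi_j$ satisfies $0\le\tilde\Phi\le H$, $|\nabla_j\tilde\Phi|\le C_1r$ for all $j$, and $\|\nabla^2\tilde\Phi\|\le C_1$.*

Define the nested tubes
$$G_j=\{x:\ |u_i-c_i|\le r\text{ for all }i\le j\},\qquad G_0=\mathbb R^{T(m+3)},\qquad G=G_{2T}.$$
Inside $G_{j-1}$, block $j$ is never pushed away from its secret, whatever the later blocks do.

**Lemma 2.** *Fix all blocks except $u_j$, with $|u_i-c_i|\le r$ for $i<j$. For a unit vector $e$, let $\Psi(s)$ be the value of $U$ at $u_j=c_j+se$ minus its value at $u_j=c_j$. Then:*

1. *$\Psi$ is nondecreasing, and $\Psi(s)=s^2/2$ on $[0,r]$;*
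2. *$\Psi'(s)\ge s$ on $[0,b]$;*
3. *$\Psi'(s)\ge s/2$ on $[8R_j,\infty)$.*

### 3.2 Descending through the Tubes

The next lemma replaces the global Lyapunov condition by an estimate along one normal ray.

**Lemma 3.** *Let $w(s)=s^{k-1}e^{-\Psi(s)}$, with $\Psi\in C^1$ and $1\le k\le m$. Assume one of the following.*

- *(A) $\Psi'(s)\ge s/2$ for all $s\ge r/4$.*
- *(B) $K\ge2$, $k=3$, $\Psi$ is nondecreasing, $\Psi(s)=s^2/2$ on $[0,r]$, and $\Psi'(s)\ge s/2$ for $s\ge8R_{\rm hole}$.*

*Then for every $\tau\in[r/4,r/2]$ and every test function $g$ with $g(\tau)=0$,*
$$\int_r^\infty w\le\delta\,w(\tau),\qquad \int_\tau^\infty g^2w\le C\Gamma\int_\tau^\infty (g')^2w. \tag{1}$$

We apply it to the first block that is out of position. Different blocks use different parts of the gradient, so summing over blocks costs no factor $T$ in the energy.

**Proposition 3.** *For every test function $f$,*
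$$\int_{G^c}f^2d\pi\le C\Gamma\int|\nabla f|^2d\pi+\frac18\int f^2d\pi. \tag{2}$$
*Consequently $\pi(G)\ge7/8$, and $\pi$ satisfies $\mathrm{PI}(c/\Gamma)$.*

### 3.3 Placing a Minimizer at the Origin

The minimizer of $U$ is the secret itself. We add a second global minimum that carries little mass and reveals nothing.

Let $v\in\mathbb R^D$ and $\chi(v)=1-\alpha(4|v|/\sqrt D)$. Take $D=\lceil C_2H\rceil$, with $C_2$ so large that
$$H\|\nabla^2\chi\|\le\tfrac12,\qquad e^H\gamma_D\big(|v|<\sqrt D/2\big)\le\tfrac1{16}. \tag{3}$$
This is possible because $\|\nabla^2\chi\|\le C/D$, and the Gaussian probability is at most $e^{-D/4}$ by the Chernoff bound. Define
$$\mathcal V(x,v)=W(x)+\frac{|v|^2}2-H+\chi(v)\big(H-\Phi(x)\big),\qquad \nu\propto e^{-\mathcal V}. \tag{4}$$
Its dimension is $d_0=T(m+3)+D\le CTm$.

**Lemma 4.** *The potential $\mathcal V$ attains its minimum $-H$ at the origin. There is an absolute constant $L\ge4C_1+1$ with $\|\nabla^2\mathcal V\|\le L$. The measure $\nu$ satisfies $\mathrm{PI}(c/\Gamma)$ and $\mathrm{LSI}(c/(\Gamma Tm))$. Moreover,*
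$$\nu(G\times\mathbb R^D)\ge\frac{14}{17},\qquad \int e^{-\mathcal V}\le2e^H(2\pi)^{d_0/2}.$$

Rescaling and padding give the conclusion of Step 1.

**Theorem 2.** *There are constants $C_3,C_4$ such that, for $d\ge C_3Tm$ and all secrets, the potential*
$$V_{p,q}(\xi',\xi'')=\mathcal V(\xi'/\sqrt L)+|\xi''|^2/2,\qquad (\xi',\xi'')\in\mathbb R^{d_0}\times\mathbb R^{d-d_0},$$
*satisfies Assumptions 1–3 with $\kappa=C_4\Gamma$ and $\Delta=C_3Tm$. Its Gibbs measure also satisfies $\mathrm{LSI}(1/(C_4\Gamma Tm))$.*

## 4 Step 2: Progress Analysis of the Queries

A query to $V_{p,q}$ can be simulated by one query to $\mathcal V$, with step at most $1/L$ in the restricted Gaussian case. We therefore work with $\mathcal V$. The proofs are in Appendix C.

### 4.1 Localization of a Query

To a query at $(x,v)$, with $x=(u_j)$, we attach an *anchor* $\bar x=(\bar u_j)=(\bar y_1,\bar z_1,\dots,\bar y_T,\bar z_T)$. For a local query, $\bar x=x$. For a restricted Gaussian query with step $\eta$,
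$$\bar u_j=\operatorname*{argmin}_u\Big\{W_j(u)+\frac{|u-u_j|^2}{2\eta}\Big\}.$$
The anchor is computed from the query without using the secrets. Let
$$E(\bar x)=\{x'=(u_j'):\ |u'_j-\bar u_j|\le r\text{ for all }j\}.$$

**Lemma 5.** *Let $\tilde\Phi$ be a partial sum of the $\Phi_j$ that agrees with $\Phi$ on $E(\bar x)$. Replacing $\Phi$ by $\tilde\Phi$ in (4) changes the law of the answer by at most $2T\delta$ in total variation.*

### 4.2 An Idealized Oracle

The idealized oracle keeps a level $\ell\in\{0,\dots,T\}$, initially $0$. A query made at level $\ell$ is called

- a *hit* if $\ell<T$ and $|\bar z_{\ell+1}-q_{\ell+1}|\le2b+r$;
- *lucky* if $|\bar y_t-p_t|\le3r$ for some $t\ge\ell+2$.

After a hit, the level increases by one. With $\ell'$ the updated level, the oracle answers as if $\Phi$ were
$$\Phi^{\ell'}=\sum_{j\le\min\{2\ell'+1,\,2T\}}\Phi_j .$$
This function involves only the keys $p_t$ with $t\le\ell'+1$ and the holes $q_t$ with $t\le\ell'$.

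**Lemma 6.** *If a query is not lucky, then $\Phi=\Phi^{\ell'}$ on $E(\bar x)$.*

The true oracle thus behaves like the idealized one, against which the holes have to be found in order.

**Proposition 4.** *Let the secrets be independent and uniform. If an algorithm makes at most $N$ queries and $N+1\le KT/22$, then its output lies in $G\times\mathbb R^D$ with probability less than $1/7$.*

## 5 Query Lower Bounds under Isoperimetry

Combining the two steps gives the main result. The proofs are in Appendix D.

**Theorem 3.** *There are absolute constants $c,C>0$ with the following property. If $\kappa\ge C$ and $C\log\kappa\le\Delta\le d$, then*
$$Q_{\rm PI}(d,\kappa,\Delta)\ge\frac{c\,\Delta}{\log(\kappa\Delta)}\max\Big\{1,\frac{\kappa}{\log(\kappa\Delta)}\Big\},\qquad Q_{\rm LSI}(d,\kappa,\Delta)\ge\frac{c\,\kappa}{\log^2\kappa}.$$

**Corollary 1.** *In the same range,*
$$\frac{c\,\kappa\Delta}{\log^2(\kappa\Delta)}\le Q_{\rm PI}\le C\kappa\Delta,\qquad \frac{c\,\kappa}{\log^2\kappa}\le Q_{\rm LSI}\le C\kappa\log\Delta .$$

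The lower bounds apply in particular to algorithms that use only values and gradients. They rule out any guarantee of the form $\kappa^{1-\epsilon}\mathrm{poly}(d)$ under either inequality: take $\Delta=d\asymp\log\kappa$. Under the Poincaré inequality, they also rule out any guarantee of the form $\mathrm{poly}(\kappa)\,d^{1-\epsilon}$ from a start with $\Delta=d$.

**Conclusion and future work.** Under a Poincaré inequality, the factor $\kappa\Delta$ in the mixing time of the Langevin dynamics is paid by every algorithm, up to logarithms. Three questions remain:

1. the extra cost of using gradients in place of restricted Gaussian queries;
2. the optimal dependence on the accuracy;
3. lower bounds for inequalities that interpolate between Poincaré and log-Sobolev.

## Appendix A. Related Work

We group earlier work by the role it plays here.

- **Lower bounds for sampling.** The bounds of Chewi et al. (2023a) concern strongly log-concave targets, and so apply to our classes. Mousavi-Hosseini et al. (2023) show that the dependence on the initial divergence is necessary for the Langevin diffusion and its standard discretization. He and Zhang (2025) prove exponential lower bounds when no isoperimetry is assumed. Chewi et al. (2023b) prove lower bounds in Fisher information, in part by hiding one well among many candidates. A single hole block is a construction of that kind, and our log-Sobolev bound, which uses one stage, is close to it in spirit. The new point is that many such searches can be placed in series without increasing $\kappa$ by more than a logarithm.

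- **Lower bounds for optimization.** Functions that reveal one coordinate at a time go back to Nemirovski and Yudin (1983). Our multiplicative gates are modelled on Carmon et al. (2020). Yue et al. (2023) rule out acceleration under the Polyak–Łojasiewicz inequality, which is the zero-temperature limit of the log-Sobolev inequality (Chewi and Stromme, 2024). Those results do not control $\Delta$, and in our setting the minimizer is known.

- **Poincaré inequalities by localization.** The Lyapunov method is due to Bakry et al. (2008), and was developed at low temperature by Menz and Schlichting (2014). Gong, He and Shen (2025) combine it with tensorization on a tubular neighborhood, which is the scheme we adapt. Capel et al. (2026) use Lyapunov functions at low temperature on manifolds. The East model is a discrete chain with a constant spectral gap and a linear mixing time (Aldous and Diaconis, 2002; Ganguly et al., 2015). It guided our construction.

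## Appendix B. Proofs of Results in Section 3

### B.1 Proof of Lemma 1

The Hessian of a radial function $h(|u|)$ has eigenvalues $h''(|u|)$ and $h'(|u|)/|u|$. This gives the claim for $W$. It also gives, in every dimension,
$$0\le a\le1,\quad|\nabla a|\le C/r,\quad\|\nabla^2a\|\le C/r^2,\qquad 0\le F\le b^2,\quad|\nabla F|\le Cr,\quad\|\nabla^2F\|\le C .$$
By the product rule, $0\le\Phi_j\le b^2$, $|\nabla\Phi_j|\le Cr$ and $\|\nabla^2\Phi_j\|\le C$. Each block occurs in at most three of the $\Phi_j$, so the bounds on partial sums follow. ∎

### B.2 Proof of Lemma 2

The gates in $\Phi_j$ involve only earlier blocks, so they equal $1$. Block $j$ enters the later summands only through the factor $a(u_j-c_j)$. As a function of $u=u_j$, therefore,
$$U=W_j(u)-F(u-c_j)-\theta\,a(u-c_j)+\text{const},\qquad\theta\ge0 .$$
The convex function $W_j\ge0$ vanishes on the ball of radius $r$ around $c_j$. So each of the three terms is nondecreasing along the ray. On $[0,r]$ only the funnel term varies, and on $[0,b]$ its derivative is $s$. This proves the first two claims.

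Let $s\ge8R_j$ and $u=c_j+se$. Then $|u|\ge7R_j$, so $\omega'(|u|-R_j)\ge|u|-2R_j\ge\frac57|u|$. Also $u\cdot e\ge s-R_j\ge\frac78s$. Hence $\nabla W_j(u)\cdot e\ge\frac58s$, which proves the third claim. ∎

### B.3 Proof of Lemma 3

Since $m\ge5$ and $\Lambda\ge64$, we have $r\ge16$. At any $s\ge r/4$ where $\Psi'(s)\ge s/2$, we have $s^2\ge4m$, and so
$$(\log w)'(s)\le\frac ms-\frac s2\le-\frac s4\le-1. \tag{5}$$

**Case (A).** Inequality (5) holds on $[\tau,\infty)$. Therefore
$$\int_r^\infty w\le w(r)\le e^{-(r^2-\tau^2)/8}w(\tau)\le e^{-6m}w(\tau)\le\delta w(\tau).$$
Integration by parts gives $\int_\tau^\infty g^2w\le-\int_\tau^\infty g^2w'=2\int_\tau^\infty gg'w$. The Cauchy–Schwarz inequality then yields the second part of (1) with constant $4$.

**Case (B).** Put $R=8R_{\rm hole}+1$, so that $R^3\le CKr^3$. Inequality (5) holds on $[R-1,\infty)$. Also $\Psi\ge r^2/2$ on $[r,\infty)$, and $w(\tau)\ge e^{-r^2/8}$. Hence
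$$\int_r^\infty w\le\Big(\frac{R^3}3+R^2\Big)e^{-r^2/2}\le CKr^3e^{-3r^2/8}w(\tau)\le C\,2^me^{-\Lambda m/4}\,w(\tau).$$
The last constant $C$ does not depend on $\Lambda$. We fix $\Lambda$ so that the right side is at most $\delta w(\tau)$ for all $m\ge5$.

Let $I=\int_\tau^\infty(g')^2w$. Since $\Psi$ is nondecreasing,
$$g(s)^2\le I\int_\tau^s\frac{e^{\Psi(\sigma)}}{\sigma^2}\,d\sigma\le\frac{I\,e^{\Psi(s)}}\tau,\qquad\text{and so}\qquad\int_\tau^Rg^2w\le\frac{R^3}{3\tau}I .$$
Let $\zeta(s)=\min\{(s-R+1)_+,1\}$. By (5) and integration by parts,
$$\int\zeta g^2w\le\int(2\zeta gg'+\zeta'g^2)w\le\frac12\int\zeta g^2w+2I+\int_{R-1}^Rg^2w .$$
Thus $\int_R^\infty g^2w\le4I+2\int_\tau^Rg^2w$. Altogether,
$$\int_\tau^\infty g^2w\le(4+R^3/\tau)\,I\le CKr^2I .\qquad∎$$

### B.4 Proof of Proposition 3

Fix $j$, the other blocks and a direction $e$ as in Lemma 2, and let $k$ be the dimension of block $j$. If $R_j=R_{\rm key}$, then $b=8R_j$, and Lemma 2 gives case (A) of Lemma 3. Otherwise it gives case (B).

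Restrict $f$ to the ray and apply (1) to $g=f-f(\tau)$:
$$\int_r^\infty f^2w\le2\int_\tau^\infty g^2w+2f(\tau)^2\int_r^\infty w\le C\Gamma\int_0^\infty(f')^2w+2\delta f(\tau)^2w(\tau).$$
Average over $\tau\in[r/4,r/4+1]$. The last term is then at most $2\delta\int_0^\infty f^2w$. Integrating over $e$ and over the other blocks gives
$$\int_{G_{j-1}\setminus G_j}f^2d\pi\le C\Gamma\int|\nabla_jf|^2d\pi+2\delta\int f^2d\pi .$$
The sets $G_{j-1}\setminus G_j$ partition $G^c$, and $4T\delta\le1/8$. Summing over $j$ proves (2). Taking $f=1$ gives $\pi(G)\ge7/8$.

On $G$, all gates equal $1$ and the walls vanish, so
$$U=-H+\frac12\sum_j|u_j-c_j|^2. \tag{6}$$
Hence $\pi$ conditioned on $G$ is a product of Gaussians restricted to balls. It satisfies $\mathrm{PI}(1)$ by Proposition 1.

Subtract a constant from $f$ so that $\int_Gf\,d\pi=0$. Then $\int_Gf^2d\pi\le\int|\nabla f|^2d\pi$. Adding (2) gives
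$$\tfrac78\,\mathrm{Var}_\pi(f)\le\tfrac78\int f^2d\pi\le(C\Gamma+1)\int|\nabla f|^2d\pi .\qquad∎$$

### B.5 Proof of Lemma 4

**Minimum and smoothness.** Every term of (4) other than $-H$ is nonnegative and vanishes at the origin. The $xx$ and $vv$ blocks of the Hessian are bounded by Lemma 1 and (3). The mixed block has norm at most $|\nabla\chi|\,|\nabla\Phi|\le C\sqrt{Tr^2/D}\le C$.

**Mass.** Let $S=\{|v|\ge\sqrt D/2\}$. We can write
$$e^{-\mathcal V}=e^{-U(x)}e^{-|v|^2/2}\,\psi(x,v),\qquad\psi=e^{(1-\chi)(H-\Phi)} .$$
Here $1\le\psi\le e^H$, and $\psi=1$ for $v\in S$. By (3), $1\le\int\psi(x,v)\,d\gamma_D(v)\le17/16$ for every $x$. This has three consequences:

- the $x$-marginal of $\nu$ lies between $\frac{16}{17}\pi$ and $\frac{17}{16}\pi$;
- $\pi\otimes\gamma_D\le\frac{17}{16}\nu$;
- the conditional law $\nu_x$ of $v$ given $x$ satisfies $\nu_x(S)\ge1/2$.

The first gives $\nu(G\times\mathbb R^D)\ge\frac{16}{17}\cdot\frac78=\frac{14}{17}$. By (6) and $\pi(G)\ge7/8$,
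$$\int e^{-\mathcal V}\le\tfrac{17}{16}\cdot\tfrac87\,e^H(2\pi)^{d_0/2}\le 2e^H(2\pi)^{d_0/2}.$$

**Poincaré inequality.** By (3), $\nabla_v^2\mathcal V\succeq I/2$, so $\nu_x$ satisfies $\mathrm{PI}(1/2)$. Let $g(x)$ be the average of $f(x,\cdot)$ under $\gamma_D$ conditioned on $S$. This is also its average under $\nu_x$ conditioned on $S$. By Jensen's inequality,
$$\int(f-g)^2d\nu_x\le\Big(1+\frac1{\nu_x(S)}\Big)\mathrm{Var}_{\nu_x}(f)\le6\int|\nabla_vf|^2d\nu_x .$$
We also have $|\nabla g|^2\le2\int|\nabla_xf|^2d\gamma_D$. Proposition 3 now gives
$$\mathrm{Var}_\nu(f)\le2\int(f-g)^2d\nu+\frac{17}8\mathrm{Var}_\pi(g)\le C\Gamma\int|\nabla f|^2d\nu .$$

**Log-Sobolev inequality.** Write $\mathcal V=\mathcal W+\Theta$ with $\mathcal W=W+|v|^2/2$. Then $\Theta\le0$, and
$$|\nabla\Theta|^2\le|\nabla\Phi|^2+H^2|\nabla\chi|^2\le CTm .$$
Since $\omega\le(\omega')^2+1$, we have $\mathcal W\le|\nabla\mathcal W|^2+2T$. It follows that $\mathcal V\le2|\nabla\mathcal V|^2+CTm$.

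Let $Z=\int e^{-\mathcal V}$, let $\int f^2d\nu=1$, and put $g=fe^{-\mathcal V/2}/\sqrt Z$. Integration by parts gives
$$\int|\nabla g|^2=\int\Big(|\nabla f|^2+f^2\big(\tfrac12\mathrm{tr}\,\nabla^2\mathcal V-\tfrac14|\nabla\mathcal V|^2\big)\Big)d\nu .$$
Apply the Euclidean log-Sobolev inequality to $g$, with the constant $2$ enlarged to $8$:
$$\mathrm{Ent}_\nu(f^2)\le8\int|\nabla f|^2d\nu+\int f^2\big(\mathcal V-2|\nabla\mathcal V|^2+4\,\mathrm{tr}\,\nabla^2\mathcal V+\log Z\big)d\nu .$$
The last bracket is at most $CTm$. By homogeneity, every test function satisfies
$$\mathrm{Ent}_\nu(f^2)\le8\int|\nabla f|^2d\nu+CTm\int f^2d\nu .$$
Apply this to $f-\nu f$, and use the inequality of Rothaus and the Poincaré inequality. This gives $\mathrm{LSI}(c/(\Gamma Tm))$. ∎

### B.6 Proof of Theorem 2

Choose $C_3$ so that $d_0\le C_3Tm$. Assumption 1 follows from Lemma 4. Rescaling divides the constants of both functional inequalities by $L$, and the Gaussian factor is handled by Proposition 1.

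Write $V=V_{p,q}$. Assumption 1 gives $V(\xi)\le V(0)+|\xi|^2/2$, and $V(0)=-H$. Hence
$$\frac{\gamma_d(\xi)}{\mu(\xi)}\le\frac{e^{-H}\int e^{-V}}{(2\pi)^{d/2}}\le2L^{d_0/2}.$$
This is at most $e^{C_3Tm}$ after enlarging $C_3$. ∎

## Appendix C. Proofs of Results in Section 4

### C.1 Proof of Lemma 5

For a local query, the two potentials agree near the query point, so the answers are equal.

Consider a restricted Gaussian query with step $\eta\le1/L$, for either potential. Condition the answer on its $v$-component and on all blocks except the $j$-th. The conditional potential is the sum of two functions:

- an $L$-strongly convex function, minimized at $\bar u_j$;
- a function that is $C_1r$-Lipschitz, by Lemma 1 and $0\le\chi\le1$.

Along any ray from $\bar u_j$, its derivative is at least $Ls-C_1r$. This is at least $s$ for $s\ge r/4$, since $L\ge4C_1+1$. Case (A) of Lemma 3, averaged over a unit interval of $\tau$, gives $\int_r^\infty w\le\delta\int_0^\infty w$. So the block is farther than $r$ from $\bar u_j$ with probability at most $\delta$.

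By a union bound, both answer laws give mass at least $1-2T\delta$ to $E(\bar x)\times\mathbb R^D$. Their densities are proportional on this set. Their total variation distance is therefore at most $2T\delta$. ∎

### C.2 Proof of Lemma 6

Let $\ell$ be the level before the query. If $\ell=T$, there is nothing to prove.

Otherwise, on $E(\bar x)$ we have $|y_t-p_t|>2r$ for every $t\ge\ell+2$. The corresponding gates vanish, so $\Phi_j=0$ for $j\ge2\ell+4$. Thus $\Phi=\Phi^{\ell+1}$ on $E(\bar x)$, which settles the case of a hit.

If the query is not a hit, then $|z_{\ell+1}-q_{\ell+1}|>2b$ on $E(\bar x)$. The funnel and the gate of this hole both vanish. So do $\Phi_{2\ell+2}$ and, if it exists, $\Phi_{2\ell+3}$. Hence $\Phi=\Phi^\ell$ on $E(\bar x)$. ∎

### C.3 Proof of Proposition 4

We may assume that exactly $N$ queries are made, and we count the output as a final local query. First run the algorithm against the idealized oracle. Represent the randomness of the algorithm and of the oracle by seeds that are independent of the secrets.

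**Lucky queries.** Fix $t$, the seeds, and all secrets except $p_t$. The anchors of the queries made at levels $\ell\le t-2$ do not depend on $p_t$. Each is within $3r$ of at most one point of $\mathcal P$. Summing over $t$, the probability of a lucky query is at most
$$(N+1)T\delta\le\frac{KT^2}{22\cdot32KT^2}=\frac1{704}.$$

**Hits.** Fix the seeds and the keys $p$. If there are $T$ hits, then the set of their times determines $q$. We see this by induction along the run.

- The earlier answers determine the next anchor.
- At a hit, $q_{\ell+1}$ is the unique point of $\mathcal Q$ within $2b+r$ of $\bar z_{\ell+1}$.
- The answer depends only on the query, the seeds, the keys, and the holes already hit.

So at most $\binom{N+1}T$ values of $q$ lead to $T$ hits. Their probability is at most
$$\binom{N+1}TK^{-T}\le\Big(\frac{e(N+1)}{KT}\Big)^T\le\frac18 .$$

**The output.** Suppose the output lies in $G\times\mathbb R^D$ and is not lucky. Since $|\bar y_T-p_T|\le r$, the level before this last query is at least $T-1$. Since $|\bar z_T-q_T|\le r$, the level after it is $T$. So there are $T$ hits.

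**Coupling.** By Lemmas 5 and 6, we can couple the true and idealized runs step by step until the first lucky query. The probability that they separate before then is at most $2NT\delta\le2/704$. The true output therefore lies in $G\times\mathbb R^D$ with probability at most $\frac18+\frac3{704}<\frac17$. ∎

## Appendix D. Proofs of Results in Section 5

### D.1 Proof of Theorem 3

Suppose that a class of targets contains all the potentials $V_{p,q}$ built from some $T,K$ with $KT\ge44$. Take an algorithm with $N+1\le KT/22$.

By Proposition 4, there is a choice of secrets for which the rescaled output lies in $G\times\mathbb R^D$ with probability less than $1/7$. By Lemma 4, the target gives this event probability at least $14/17$. The total variation error thus exceeds $1/2$. Hence the complexity of the class is at least
$$KT/22-1\ge KT/44. \tag{7}$$

**Poincaré inequality.** Let $\lambda=\log(\kappa\Delta)$. We may assume $C_3,C_4\ge1$. Choose
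$$T=\Big\lfloor\frac{\Delta}{9C_3\lambda}\Big\rfloor,\qquad K=\max\Big\{1,\Big\lfloor\frac{\kappa}{9C_4\Lambda\lambda}\Big\rfloor\Big\}.$$
If the constant $C$ in the theorem is large, then $\Delta\ge C\log\kappa$ implies $T\ge44$.

Since $K\le\kappa$ and $T\le\Delta$, we have $m\le9\lambda$. Therefore $C_3Tm\le\Delta\le d$. We also have $C_4\Gamma\le\kappa$. For $K=1$ this is the condition $\kappa\ge C_4$, and for $K\ge2$ it follows from $\Gamma=K\Lambda m$.

By Theorem 2, every $V_{p,q}$ satisfies Assumptions 1–3. Finally $T\ge c\Delta/\lambda$ and $K\ge c\max\{1,\kappa/\lambda\}$, so (7) proves the first bound.

**Log-Sobolev inequality.** Choose $T=1$ and $K=\lfloor\kappa/(81C_4\Lambda\log^2\kappa)\rfloor$. For large $C$, we have $K\ge44$ and $m\le9\log\kappa$. Then
$$C_4\Gamma Tm=C_4K\Lambda m^2\le\kappa,\qquad C_3Tm\le\Delta\le d .$$
Theorem 2 and (7) prove the second bound. ∎

### D.2 Proof of Corollary 1

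The lower bounds are those of Theorem 3. For the upper bounds, run the proximal sampler from $\gamma_d$ with $\eta=1/2$. By Assumption 3, the initial $\chi^2$-divergence is at most $e^\Delta$, and the initial KL divergence is at most $\Delta$.

By Proposition 2, under $\mathrm{PI}(1/\kappa)$ the former drops below $1$ after $C\kappa\Delta$ iterations. Under $\mathrm{LSI}(1/\kappa)$ the latter drops below $1/2$ after $C\kappa\log\Delta$ iterations. In each case the total variation error is then at most $1/2$. ∎
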